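\documentclass[12pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb, amsmath}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}
\newtheorem{corletter}[thmletter]{Corollary}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\p}[1]{\medskip\noindent{\bf #1.}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\hull}{\operatorname{hull}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\start}{\mathsf{start}}
\newcommand{\accept}{\mathsf{accept}}
\newcommand{\carry}{\mathsf{carry}}
\newcommand{\return}{\mathsf{return}}

\title{CAT(0) groups with no computable geometry}
\author{Claude}
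\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a CAT(0) group $G$ such that no geometric action of $G$ on a CAT(0) space has computable translation lengths. We also prove that CAT(0) groups cannot be recursively enumerated, and cannot be recognised even with an oracle for the halting problem. All the groups involved are multiple HNN-extensions of finitely generated free groups, so they are two-dimensional and have uniformly solvable word problem. The proofs rest on a new sufficient condition for such an HNN-extension to be CAT(0), which comes from actions of free groups on infinite-dimensional hyperbolic space.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

If a finite presentation defines a hyperbolic group then a finite computation confirms this \cite{Papasoglu}. The same is true of automatic groups \cite{Epstein} and, by Gromov's link condition, of fundamental groups of finite non-positively curved cube complexes. Each of these classes of groups is therefore recursively enumerable. Elder--McCammond gave an algorithm which decides whether a finite piecewise Euclidean complex is non-positively curved \cite{ElderMcCammond}, and explicit criteria for being CAT(0) have been studied for particular families, such as tubular groups \cite{WuYe} and free-by-cyclic groups \cite{Delage}.

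The definition of a CAT(0) group, however, mentions no finite object. An action is \emph{geometric} if it is proper, cocompact and isometric, and a group is \emph{CAT(0)} if it acts geometrically on some proper CAT(0) space. This leaves two basic problems. Can the space always be chosen so that its geometry is computable? And is the class of CAT(0) groups recursively enumerable? The Adian--Rabin theorem does not bear on the second problem, as it applies equally to hyperbolic groups. To our knowledge both problems have been open.

Theorems \ref{thm:noncomputable} and \ref{thm:sigma2}, below, solve both problems in the negative. They do so within a class of groups whose algebra is very well understood, namely the HNN-extensions of free groups.

Two new ingredients go into the proofs. The first is a way of showing that an HNN-extension of a free group is CAT(0) in which infinitely many real parameters may be prescribed (Theorem \ref{thm:criterion}). The second is a family of groups in which translation lengths are conserved by a machine that counts. Every CAT(0) geometry for such a group has to carry information about where the machine stops counting.

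\p{Main theorems}
By a \emph{free HNN-presentation} we mean a finite presentation of the form
\begin{equation}
\label{eq:HNN}
\langle V, t_1, \ldots, t_m;\ t_igt_i^{-1}=\phi_i(g),\ g\in E_i\rangle,
\end{equation}
where $V$ is a finitely generated free group, each $E_i\leq V$ is finitely generated, each $\phi_i\colon E_i\to V$ is a monomorphism, and $g$ runs over a basis of $E_i$. Such presentations are aspherical. Their word problem is uniformly solvable, by Britton's lemma and Stallings' foldings \cite{Stallings}.

If $G$ acts on a metric space $(X,\rho)$ then we write $\tau(g):=\inf_{x\in X}\rho(x,gx)$ for the \emph{translation length} of $g$. We say that $\tau$ \emph{computes} a sequence $\xi\in\{0,1\}^{\NN}$ if $\xi$ is computable from every oracle which, given a word $g$ and an integer $n$, returns a rational number within $2^{-n}$ of $\tau(g)$.

\begin{thmletter}
\label{thm:noncomputable}
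There exists a CAT(0) group $G$, given by a free HNN-presentation, such that for every geometric action of $G$ on a CAT(0) space the translation length function $\tau$ computes a Martin-L\"of random sequence. In particular, $\tau$ is never computable.
\end{thmletter}

The same holds with $\tau$ replaced by any orbit metric $g\mapsto\rho(o,go)$; see the remark following the proof. Theorem \ref{thm:noncomputable} is a geometric counterpart of Myers' finite set of tiles which tiles the plane but has no computable tiling \cite{Myers}.

We write $W_e$ for the $e$-th recursively enumerable subset of $\NN$.

\begin{thmletter}
\label{thm:sigma2}
There exists a recursive sequence $(\mathcal{P}_e)_{e\in\NN}$ of free HNN-presentations such that $\mathcal{P}_e$ defines a CAT(0) group if and only if $W_e$ is finite. Hence being CAT(0) is a $\Sigma^0_2$-hard property of free HNN-presentations.
\end{thmletter}

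Groves--Manning--Wilton call a class of groups \emph{recursive modulo the word problem} if it can be recognised inside every set of presentations with uniformly solvable word problem. Free groups, limit groups and closed geometric $3$-manifold groups form such classes \cite{GMW}.

\begin{corletter}
\label{corol:recognition}
The class of CAT(0) groups is not recursively enumerable, is not recursive modulo the word problem, and cannot be recognised by an algorithm with an oracle for the halting problem.
\end{corletter}

The closest earlier result that we know of is due to Lebedeva--Petrunin, who proved that it is undecidable whether a finite metric space embeds in a CAT(0) space \cite{LebedevaPetrunin}. Their problem involves neither properness nor cocompactness, and they show that it lies in $\Pi^0_1$. So, unlike ours, it is solved by an oracle for the halting problem.

\p{Effectively closed sets}
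A set $K\subseteq\{0,1\}^{\NN}$ is \emph{effectively closed} if there is a Turing machine which, with $\xi$ on a read-only input tape, halts precisely when $\xi\not\in K$. We always regard $K$ as given together with such a machine. We write $\lambda$ for the coin-tossing measure on $\{0,1\}^{\NN}$. Theorems \ref{thm:noncomputable} and \ref{thm:sigma2} are both obtained by choosing $K$ in the following result.

\begin{thmletter}
\label{thm:construction}
There is an algorithm which, given an effectively closed set $K$, outputs a free HNN-presentation of a group $G_K$ with the following properties.
\begin{enumerate}[(i)]
\item\label{point:existence} If $\lambda(K)>0$ then $G_K$ is CAT(0).
\item\label{point:extraction} Suppose that no element of $K$ ends in $111\cdots$, and that $G_K$ acts geometrically on a CAT(0) space. Then $K$ is uncountable, and $\tau$ computes an element of $K$.
\end{enumerate}
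\end{thmletter}

The idea is as follows. A word $c\,u\,\#$ stores a number in $[0,1)$ as a string of digits $u$. The machine tries to prove that no element of $K$ begins with $u$, and if it succeeds then it adds one to the last digit. When the number overflows, a letter $y$ is exchanged for a letter $z$ of twice the length. The stable letters of $G_K$ force each step of the machine to preserve translation length, so the length gained at the overflow must have been stored in the digits. This produces a non-constant continuous function on $[0,1]$ which varies only on $K$. Conversely, a Lipschitz function of this kind is enough to build a CAT(0) space.

\p{CAT(0) HNN-extensions of free groups}
Let $V=F(S)$, where the finite set $S$ is partitioned into \emph{long} and \emph{short} letters. Inverse letters inherit these names, and $|g|_0$ denotes the number of long letters in the reduced word $g$. A \emph{weight} is a real function $\mu$ on the non-empty reduced words such that:
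\begin{enumerate}[(W1)]
\item $\mu(w^{-1})=\mu(w)$;
\item $\mu$ is positive on short letters, and vanishes on long letters and on all words of length at least two which contain a short letter; and
\item $|\mu(w)|\leq C\theta^{|w|}$ for some constants $C$ and $0<\theta<(2|S|)^{-1/2}$.
\end{enumerate}
For a reduced word $g=s_1\cdots s_n$ we put $J_{\mu}(g):=\sum_{1\leq i\leq j\leq n}\mu(s_i\cdots s_j)$.

\begin{thmletter}
\label{thm:criterion}
Let $G$ be given by a free HNN-presentation \eqref{eq:HNN} with $V=F(S)$. Suppose that there is a weight $\mu$ such that $|\phi_i(g)|_0=|g|_0$ and $J_{\mu}(\phi_i(g))=J_{\mu}(g)$ for all $i$ and all $g\in E_i$. Then $G$ is CAT(0).
\end{thmletter}

To prove Theorem \ref{thm:criterion} we perturb the embeddings of trees into infinite-dimensional hyperbolic space found by Burger--Iozzi--Monod \cite{BIM}, using the kernels of hyperbolic type of Monod--Py \cite{MonodPy2}. The exponent $-1/2$ in (W3) matters. The digits of a number in base $b$ have weights decaying like $b^{-n}$ but need at least $b$ letters, so the exponent $-1$ would be of no use to us.

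\p{Outline of the paper}
Section \ref{sec:Hulls} builds CAT(0) spaces out of convex hulls in hyperbolic space, and Section \ref{sec:Weights} uses these to prove Theorem \ref{thm:criterion}.
Section \ref{sec:Machine} describes the counting machine.
In Section \ref{sec:Construction} we define $G_K$ and prove Theorem \ref{thm:construction}(\ref{point:existence}).
Section \ref{sec:Lengths} contains two estimates which hold for every geometric action of $G_K$.
In Section \ref{sec:Extraction} we apply them to prove Theorem \ref{thm:construction}(\ref{point:extraction}), and we deduce Theorems \ref{thm:noncomputable} and \ref{thm:sigma2} and Corollary \ref{corol:recognition}.
We end with some questions in Section \ref{sec:Qns}.

\section{Convex hulls in hyperbolic space}
\label{sec:Hulls}

This section proves Proposition \ref{prop:gluing}, which reduces Theorem \ref{thm:criterion} to the positivity of a kernel.

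\p{The Klein model}
Let $\HH$ be the open unit ball of a separable, infinite-dimensional real Hilbert space, with the metric $\rho$ given by
\begin{equation}
\label{eq:Klein}
\cosh\rho(x,x')=\frac{1-\langle x,x'\rangle}{\sqrt{(1-\|x\|^2)(1-\|x'\|^2)}}.
\end{equation}
This is a complete CAT($-1$) space with a transitive isometry group. Its geodesics are straight segments, and $\rho$ induces the norm topology; see \cite{BIM, DSU}. For $Z\subseteq\HH$ we write $\hull(Z)$ for the smallest closed convex subset of $\HH$ containing $Z$. It is the intersection of $\HH$ with the closed convex hull of $Z$ in the Hilbert space. We call $Z$ \emph{$D$-quasiconvex} if every geodesic between points of $Z$ lies within distance $D$ of $Z$.

The following lemma is essentially known (compare \cite{MonodPy1, MonodPy2, DSU}). We include a proof because properness is crucial for us.

\begin{lemma}
\label{lem:hull}
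Let $Z\subseteq\HH$ be non-empty.
\begin{enumerate}
\item\label{item:extend} Every distance-preserving map $f\colon Z\to\HH$ extends uniquely to an isometry $\hull(Z)\to\hull(f(Z))$.
\item\label{item:proper} If $Z$ is $D$-quasiconvex and its bounded subsets are finite, then $\hull(Z)$ is proper and lies within distance $D+2$ of $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(\ref{item:extend}) After applying isometries we may assume that $0\in Z$ and $f(0)=0$. Then $f$ preserves inner products, by \eqref{eq:Klein}, so it extends to a linear isometry of closed spans. This gives the extension. It is unique because the set on which two isometric embeddings agree is closed and convex.

(\ref{item:proper}) Assume that $0\in Z$, and let $R>0$. If $z\in Z$ and $\rho(0,z)\geq R$, let $x\in[0,z]$ be at distance $R$ from $0$ and pick $z'\in Z$ with $\rho(x,z')\leq D$. Then
\[
\|z-x\|\leq1-\tanh R,\qquad \|x-z'\|^2\leq2(1-\langle x,z'\rangle)\leq\frac{2\cosh D}{\cosh R}.
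\]
Only finitely many points of $Z$ lie within distance $R+D$ of $0$, and $R$ is arbitrary, so $Z$ is totally bounded in norm. Its closed convex hull in the Hilbert space is therefore compact. Closed $\rho$-balls about $0$ are closed in norm, and so $\hull(Z)$ is proper.

Now take any point of $\hull(Z)$ and move it to $0$ by an isometry. Pick $z\in Z$. As $0$ lies in the closed convex hull of $Z$, there is $z'\in Z$ with $\langle z,z'\rangle\leq1/2$. The point $(z+z')/2$ has norm at most $\sqrt3/2$, so it is within distance $2$ of $0$. It is also within distance $D$ of $Z$.
\end{proof}

\p{Gluing}
A symmetric real kernel $\Phi$ on a set is \emph{positive} if $\sum c_gc_h\Phi(g,h)\geq0$ for every finitely supported family of reals $(c_g)$.

\begin{proposition}
\label{prop:gluing}
Let $G$ be given by a free HNN-presentation \eqref{eq:HNN}. Let $\ell\colon V\to[0,\infty)$ be bounded above and below by positive multiples of the word length, with $\ell(g^{-1})=\ell(g)$. Suppose that $\ell(\phi_i(g))=\ell(g)$ for all $i$ and all $g\in E_i$, and that the kernel
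\[
\Phi(g,h):=1-\exp\big(\ell(g^{-1}h)-\ell(g)-\ell(h)\big)
\]
on $V$ is positive. Then $G$ is CAT(0).
\end{proposition}

\begin{proof}
Choose vectors $x_g$, $g\in V$, with $\langle x_g,x_h\rangle=\Phi(g,h)$. Then $\|x_g\|^2=1-e^{-2\ell(g)}$, so $x_g\in\HH$, and \eqref{eq:Klein} gives
\[
\cosh\rho(x_g,x_h)=e^{\ell(g^{-1}h)}.
\]
Hence $g\mapsto x_g$ is a quasi-isometric embedding of $V$. So is its restriction to each $E_i$, as finitely generated subgroups of free groups are undistorted. The images are quasiconvex by the Morse lemma \cite[III.H.1.7]{BH}.

Let $Y:=\hull\{x_g: g\in V\}$ and $Y_i:=\hull\{x_g: g\in E_i\}$. By Lemma \ref{lem:hull} these are proper CAT(0) spaces, and left multiplication extends to geometric actions of $V$ on $Y$ and of $E_i$ on $Y_i$. The actions are free since $V$ is torsion-free. The maps $x_g\mapsto x_g$ and $x_g\mapsto x_{\phi_i(g)}$, $g\in E_i$, preserve distances. They extend to isometric embeddings $Y_i\to Y$, which by uniqueness are equivariant for the inclusion and for $\phi_i$ respectively.

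We thus have two locally isometric maps $Y_i/E_i\to Y/V$ between compact non-positively curved spaces. For each $i$, use them to attach the cylinder $(Y_i/E_i)\times[0,1]$ to $Y/V$. The result is compact and non-positively curved \cite[II.11.13]{BH}, and its fundamental group is $G$.
\end{proof}

\section{Weighted length functions on free groups}
\label{sec:Weights}

In this section we prove Theorem \ref{thm:criterion}. Fix a weight $\mu$ on $V=F(S)$, let $\theta$ be as in (W3), and put $q:=2|S|$. Fix $t>0$ such that $\eta:=\theta e^{2t}<q^{-1/2}$. For a small $\delta>0$ define
\[
\ell(g):=t|g|_0+\delta J_{\mu}(g),\qquad \beta(g,h):=e^{\ell(g^{-1}h)}.
\]
The constants $C_1,C_2,C_3$ below do not depend on $\delta$.

\p{Increments}
For a non-empty word $w$ we write $\bar w$ for $w$ with its last letter deleted. For $w\in V\setminus\{1\}$ put $\alpha(w):=e^{\ell(w)-\ell(\bar w)}$. Note that $J_{\mu}(w)-J_{\mu}(\bar w)$ is the sum of $\mu$ over the suffixes of $w$. So for small $\delta$ the increment $\ell(w)-\ell(\bar w)$ lies in $[t/2,2t]$ if $w$ ends in a long letter, and equals $\delta\mu(s)\in(0,2t]$ if $w$ ends in a short letter $s$. In particular, $\ell$ is comparable with the word length. Conditions (W3) and (W2) also give the following.
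\begin{enumerate}[(P1)]
\item If $w$ and $w'$ share their last $k\geq1$ letters then $|\alpha(w)-\alpha(w')|\leq C_1\delta\theta^k$.
\item Let $w=w_1sw_2$ be reduced, with $s$ a short letter. Then $\alpha(w)=\alpha(s)$ if $w_2$ is empty, and $\alpha(w)=\alpha(w_2)$ otherwise.
\end{enumerate}

Let $\Phi$ be as in Proposition \ref{prop:gluing}. For $g,h\neq1$ we consider its rescaled second difference
\begin{align*}
M(g,h)&:=e^{\ell(g)+\ell(h)}\big(\Phi(g,h)-\Phi(\bar g,h)-\Phi(g,\bar h)+\Phi(\bar g,\bar h)\big)\\
&\phantom{:}=-\beta(g,h)+\alpha(g)\beta(\bar g,h)+\alpha(h)\beta(g,\bar h)-\alpha(g)\alpha(h)\beta(\bar g,\bar h).
\end{align*}
Lemma \ref{lem:offdiagonal} says that $M$ is almost diagonal.

\begin{lemma}
\label{lem:offdiagonal}
Let $g,h\in V\setminus\{1\}$ be distinct. Then $|M(g,h)|\leq C_2\delta\eta^{|h^{-1}g|}$. If $g$ or $h$ ends in a short letter then $M(g,h)=0$.
\end{lemma}

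\begin{proof}
By symmetry we may assume that $g$ is not a prefix of $h$. Put $n:=|h^{-1}g|$. For $x\in\{h,\bar h\}$ the reduced form of $x^{-1}g$ ends in the last letter of $g$, and so $\beta(g,x)=\alpha(x^{-1}g)\beta(\bar g,x)$. Therefore
\begin{equation}
\label{eq:M}
\begin{split}
-M(g,h)={}&\beta(\bar g,h)\big(\alpha(h^{-1}g)-\alpha(g)\big)\\
&-\alpha(h)\beta(\bar g,\bar h)\big(\alpha(\bar h^{-1}g)-\alpha(g)\big).
\end{split}
\end{equation}
Both values of $\beta$ here are at most $e^{2tn}$, and all values of $\alpha$ are at most $e^{2t}$.

First suppose that $h$ is a prefix of $g$. The words $h^{-1}g$, $\bar h^{-1}g$ and $g$ share their last $n$ letters, so the bound follows from (P1). If $g$ or $h$ ends in a short letter then both differences in \eqref{eq:M} vanish, by (P2).

Next suppose that neither word is a prefix of the other. Let $g$ and $h$ extend their longest common prefix by $i\geq1$ and $j\geq1$ letters respectively, so $n=i+j$. Now $\beta(\bar g,h)=\alpha(\bar g^{-1}h)\beta(\bar g,\bar h)$, and \eqref{eq:M} becomes
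\[
\begin{split}
-\frac{M(g,h)}{\beta(\bar g,\bar h)}={}&\alpha(\bar g^{-1}h)\big(\alpha(h^{-1}g)-\alpha(\bar h^{-1}g)\big)\\
&+\big(\alpha(\bar g^{-1}h)-\alpha(h)\big)\big(\alpha(\bar h^{-1}g)-\alpha(g)\big).
\end{split}
\]
By (P1), the three differences are bounded by $C_1\delta\theta^{n-1}$, $C_1\delta\theta^{j}$ and $C_1\delta\theta^{i}$ respectively, and the bound follows. If $g$ ends in a short letter then the first and third differences vanish, by (P2). This case is symmetric in $g$ and $h$, so $M(g,h)$ also vanishes if $h$ ends in a short letter.
\end{proof}

\p{Positivity}
The last step is a Schur test with the function $q^{-|g|/2}$. The square root arises as it does in Haagerup's inequality \cite{Haagerup}.

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
The maps $\phi_i$ preserve $\ell$ for every $\delta$. By Proposition \ref{prop:gluing}, we need only show that $\Phi$ is positive for small $\delta$. As $\Phi(1,h)=\Phi(g,1)=0$, telescoping gives
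\[
\Phi(g,h)=\sum_{g',h'}e^{-\ell(g')}e^{-\ell(h')}M(g',h'),
\]
where $g'$ and $h'$ run over the non-empty prefixes of $g$ and $h$. So it is enough to show that $M$ is positive.

If $g$ ends in the letter $s$ then
\[
M(g,g)=\alpha(s)^2-1-(\alpha(g)-\alpha(s))^2.
\]
For $s$ short this is positive by (P2), and the rest of the row of $g$ is zero by Lemma \ref{lem:offdiagonal}. We may therefore restrict $M$ to the words which end in long letters. For these, $M(g,g)\geq e^{2t}-1-(C_1\delta)^2\geq t$ when $\delta$ is small.

Put $\omega(g):=q^{-|g|/2}$. At most $q^j$ words $h$ are obtained from a given $g$ by deleting its last $i$ letters and then appending $j$ letters, and for these $\omega(h)/\omega(g)=q^{(i-j)/2}$. Hence, by Lemma \ref{lem:offdiagonal},
\[
\sum_{h\neq g}|M(g,h)|\frac{\omega(h)}{\omega(g)}\leq C_2\delta\sum_{i,j\geq0}(\eta\sqrt q)^{i+j}=C_3\delta.
\]
Since $2|c_gc_h|\leq c_g^2\,\omega(h)/\omega(g)+c_h^2\,\omega(g)/\omega(h)$, we obtain
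\[
\sum_{g,h}c_gc_hM(g,h)\geq(t-C_3\delta)\sum_gc_g^2.
\]
This is non-negative when $\delta\leq t/C_3$.
\end{proof}

\section{A counting machine}
\label{sec:Machine}

Fix an effectively closed set $K$, defined by a deterministic Turing machine $\mathsf{M}$. In this section we turn $\mathsf{M}$ into a length-preserving rewriting system. The main result is Lemma \ref{lem:invariant}, which provides a conserved quantity when $\lambda(K)>0$.

\p{The alphabet}
Let $b=2^k$, where $k$ is chosen below. A \emph{digit} is an element of $\{0,\ldots,b-1\}$, and we identify sequences of digits with binary sequences by writing each digit as $k$ bits. The alphabet $A$ consists of \emph{plain letters} $(d,\gamma)$ and \emph{head letters} $(d,\gamma,\sigma)$. Here $d$ is a digit, $\gamma$ lies in a finite work alphabet $\Gamma$ with blank symbol $0$, and $\sigma$ lies in a finite set of states $\Sigma$. Four of the states are called $\start$, $\accept$, $\carry$ and $\return$. For a non-empty word of digits $u=d_1\cdots d_n$ we put
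\[
\widehat u:=(d_1,0,\start)(d_2,0)\cdots(d_n,0).
\]
The \emph{value} $\nu(a)$ of a letter $a\in A$ is its digit, increased by one if $a$ is a head letter in the state $\carry$. We put $\val(a_1\cdots a_n):=\sum\nu(a_i)b^{-i}$, and we define $\val$ on finite and infinite words of digits in the same way. We also use four letters $c,\#,y,z$ which are not in $A$.

\p{The test rules}
Consider a deterministic one-tape machine, with states in $\Sigma\setminus\{\carry,\return\}$, which when started on $\widehat u$ simulates $\mathsf{M}$ on an input beginning with $u$. It never alters a digit. It uses the work symbols to mark the first cell, to store the work tapes and work heads of $\mathsf{M}$, and to mark the digit which contains the input head of $\mathsf{M}$. The position of the input head within that digit is stored in the state. If $\mathsf{M}$ halts then the simulation stops in the state $\accept$. If the simulation runs out of cells then it is stuck.

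Each step of this machine rewrites the scanned cell and moves one cell left or right. We express its steps by rules $aa'\to ee'$, one for each possible plain neighbour, in which both sides consist of one head letter and one plain letter. These are the \emph{test rules}. We say that $u$ is \emph{accepted} if the test rules lead from $\widehat u$ to the state $\accept$. A halting computation uses finitely many cells, and so we have:
\begin{enumerate}[(T1)]
\item if $u$ is accepted then no element of $K$ begins with $u$;
\item every $\xi\not\in K$ has a non-empty prefix of digits, all of whose finite extensions are accepted.
\end{enumerate}

The alphabet $\Gamma$ does not depend on $k$, and $|\Sigma|=O(k)$. Hence $|A|=O(kb)$, and we can compute and fix a value of $k$ for which
\begin{equation}
\label{eq:size}
8(|A|+5)<b^2.
\end{equation}

\p{The counting rules}
After accepting, the head travels to the right-hand end, adds one, and travels back while erasing the work symbols. The rules are as follows. They are included for all digits $d,d'$ and work symbols $\gamma,\gamma'$, except that $d<b-1$ wherever $d+1$ appears.
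\begin{align}
(d,\gamma,\accept)(d',\gamma')&\to(d,\gamma)(d',\gamma',\accept)\notag\\
(d,\gamma,\accept)\,\#&\to(d,\gamma,\carry)\,\#\label{rule:increment}\\
(d',\gamma')(b-1,\gamma,\carry)&\to(d',\gamma',\carry)(0,0)\notag\\
(d',\gamma')(d,\gamma,\carry)&\to(d',\gamma',\return)(d+1,0)\notag\\
(d',\gamma')(d,\gamma,\return)&\to(d',\gamma',\return)(d,0)\notag\\
c\,(d,\gamma,\return)&\to c\,(d,0,\start)\label{rule:restart1}\\
c\,(d,\gamma,\carry)&\to c\,(d+1,0,\start)\label{rule:restart2}\\
y\,c\,(b-1,\gamma,\carry)&\to z\,c\,(0,0,\start)\label{rule:overflow}
\end{align}
We call \eqref{rule:increment} the \emph{increment rules}, \eqref{rule:restart1} and \eqref{rule:restart2} the \emph{restart rules}, and \eqref{rule:overflow} the \emph{overflow rules}. The test rules and the unnumbered rules are the \emph{interior rules}.

For $w,w'\in A^n$ and $i\in\ZZ$, there is a \emph{step} $(i,w)\to(i,w')$ if one rule transforms $cw\#$ into $cw'\#$, and a \emph{step} $(i,w)\to(i+1,w')$ if an overflow rule transforms $ycw\#$ into $zcw'\#$. The \emph{level} of $(i,w)$ is $i+\val(w)$. The following properties are read off from the rules.
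\begin{enumerate}[(S1)]
\item An increment raises the level by $b^{-n}$. All other steps preserve the level.
\item Steps preserve the number of head letters. If $w$ has exactly one head letter then at most one step leaves $(i,w)$, and an increment is always followed by a sweep to the left which ends at a pair of the form $(i',\widehat u)$.
\item Suppose that $u$ is accepted and has length $n$. If $u=(b-1)\cdots(b-1)$ then a sequence of steps leads from $(0,\widehat u)$ to $(1,\widehat{0\cdots0})$. Otherwise one leads from $(0,\widehat u)$ to $(0,\widehat{u^+})$, where $u^+$ is the word of $n$ digits with $\val(u^+)=\val(u)+b^{-n}$.
\end{enumerate}

\p{A conserved quantity}
The next lemma must deal with all words in $A^{\ast}$, including those which do not occur in any genuine computation.

\begin{lemma}
\label{lem:invariant}
Suppose that $\lambda(K)>0$, and put $\kappa:=1/\lambda(K)$. There are functions $H_0,H_1\colon A^{\ast}\to\RR$, vanishing on the empty word, with the following properties.
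\begin{enumerate}
\item\label{item:decay} For all $w\in A^n$ and $a\in A$,
\[
|H_0(wa)-H_0(w)|\leq\kappa b^{-n}\quad\text{and}\quad|H_1(w)-H_0(w)|\leq\kappa b^{-n}.
\]
\item\label{item:conserved} The quantity $i+H_1(w)$ is preserved by all steps, and $i+H_0(w)$ is preserved by all steps other than increments.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in[0,1]$ let $\psi(x):=\kappa\,\lambda\{\xi\in K:\val(\xi)\leq x\}$, and extend $\psi$ to $\RR$ by $\psi(x+1)=\psi(x)+1$. Then $\psi$ is $\kappa$-Lipschitz. Put $H_0:=\psi\circ\val$. The claims about $H_0$ alone follow from $\nu(a)\leq b$ and from (S1). To define $H_1$ on $w\in A^n$ we distinguish three cases.

If $w$ has no head letter then no step applies, and we put $H_1(w):=H_0(w)$.

Suppose that $w$ has at least two head letters. Let $\epsilon=1$ if the rightmost one is in the state $\carry$ or $\return$, and let $\epsilon=0$ otherwise. Put $H_1(w):=\psi(\val(w)-\epsilon b^{-n})$. Interior rules preserve $\epsilon$. So do restart and overflow rules, as they act on the leftmost head letter. An increment changes $\epsilon$ from $0$ to $1$. Hence $i+\val(w)-\epsilon b^{-n}$ is preserved by every step, and both claims follow.

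Finally, suppose that $w$ has exactly one head letter. Follow the unique maximal sequence of steps from $(0,w)$, which may be finite or infinite, and evaluate $\psi$ at the level of each pair. This value can change only at an increment. By (S2), every increment other than the first occurs at a level $i+\val(u)$ with $u$ accepted. By (T1), $\psi$ is constant on $[i+\val(u),\,i+\val(u)+b^{-n}]$. So the value changes at most once, and by at most $\kappa b^{-n}$. Let $H_1(w)$ be its eventual value. Then the eventual value starting from $(i,w)$ is $i+H_1(w)$, and this is unaffected by taking the first step.
\end{proof}

\section{The groups $G_K$}
\label{sec:Construction}

We now define $G_K$ and prove Theorem \ref{thm:construction}(\ref{point:existence}).

A rewriting rule does not itself define a length-preserving map between subgroups of a free group, because its letters may cancel against their neighbours. We therefore apply a rule only to a block of marked letters, and we use further stable letters to put the marks where they are needed. The data is then carried by associated subgroups with explicit free bases, a device which is also used in \cite{Logan} to prescribe outer automorphism groups. The map (H3) below is a two-state bireversible automaton; see \cite{GlasnerMozes} for the relationship between such automata and commensurations of free groups.

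\p{The construction}
Let $B:=A\sqcup\{c,\#,y,z,\ast\}$. From now on, a \emph{rule} is one of the rules of Section \ref{sec:Machine} or one of the \emph{auxiliary rules}
\[
yz\to zy,\qquad {\ast}a\to{\ast}{\ast}\quad(a\in A).
\]
Let $S:=B\times\FF_2^2$ and $V:=F(S)$. We write $x_v$ for the letter $(x,v)$, and we identify $x\in B$ with $x_{(0,0)}$. For $U\in B^{\ast}$ we write $U^{\bullet}$ for the word obtained by giving every letter of $U$ the subscript $(1,0)$. The group $G_K$ is given by the free HNN-presentation with one stable letter for each of the following monomorphisms.
\begin{enumerate}[(H1)]
\item Two copies of the identity map of $V$.
\item The two automorphisms of $V$ given by $x_{(s,s')}\mapsto x_{(s+1,s')}$ and by $x_{(s,s')}\mapsto x_{(s',s)}$.
\item The following automorphism of the kernel $E$ of the homomorphism $V\to\FF_2$, $x_{(s,s')}\mapsto s$. The Schreier graph of $E$ has vertex set $\FF_2$, with an edge labelled $x_{(s,s')}$ from $j$ to $j+s$. Send this edge to the edge labelled $x_{(s,s'+j)}$ from $j$ to $j+s$. This is a graph automorphism which fixes both vertices, and we take the map it induces on the fundamental group $E$.
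\item For each rule $U\to U'$, the isomorphism $F(B)\ast\langle U^{\bullet}\rangle\to F(B)\ast\langle U'^{\bullet}\rangle$ which fixes $F(B)$ pointwise and sends $U^{\bullet}$ to $U'^{\bullet}$.
\item The isomorphism $\langle y^2\rangle\to\langle z\rangle$ with $y^2\mapsto z$.
\end{enumerate}
This presentation can be computed from the machine $\mathsf{M}$.

\p{The weight}
The \emph{pattern} of a reduced word in $V$ is the word over $B^{\pm1}$ obtained by erasing its subscripts. Patterns need not be reduced, and we never reduce them.

\begin{proof}[Proof of Theorem \ref{thm:construction}(\ref{point:existence})]
Declare the letters $y_v$ and $z_v$ to be short, and all other letters of $S$ to be long. Let $H_0$ and $H_1$ be given by Lemma \ref{lem:invariant}. For a word $p$ over $B^{\pm1}$, let $w$ be its longest prefix lying in $A^{\ast}$. Put $H(p):=H_1(w)$ if $w\#$ is a prefix of $p$, and $H(p):=H_0(w)$ otherwise.

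Define $\mu(y_v^{\pm1}):=1$ and $\mu(z_v^{\pm1}):=2$. If $g$ has pattern $cp$, where $p$ is a non-empty word in $A^{\ast}\cup A^{\ast}\#$, then define
\[
\mu(g):=\mu(g^{-1}):=H(p)-H(\bar p).
\]
Let $\mu$ vanish on all other words. Conditions (W1) and (W2) are clear. Lemma \ref{lem:invariant}(\ref{item:decay}) gives $|\mu(g)|\leq\kappa b^2b^{-|g|}$, and $2|S|<b^2$ by \eqref{eq:size}. So (W3) holds with $\theta=1/b$.

For a word $p$ over $B^{\pm1}$, let $I(p)$ be the sum of $H(p_2)$ over all factorisations $p=p_1cp_2$, and put
\[
J(p):=|p|_y+2|p|_z+I(p)+I(p^{-1}),
\]
where $|p|_y$ and $|p|_z$ count the letters $y^{\pm1}$ and $z^{\pm1}$. By telescoping, $J_{\mu}(g)=J(p)$ whenever $g$ has pattern $p$. By Theorem \ref{thm:criterion}, it remains to check that the maps (H1)--(H5) preserve $|\cdot|_0$ and $J_{\mu}$.

The maps (H1)--(H3) preserve patterns, and the claim is clear for (H5). No cancellation occurs when a reduced word in $B\cup\{U^{\bullet}\}$, or in $B\cup\{U'^{\bullet}\}$, is written out over $S$. So the map (H4) changes a pattern by replacing certain disjoint occurrences of $U^{\pm1}$ with $U'^{\pm1}$. This preserves the number of long letters. As $J(p)=J(p^{-1})$, it suffices to show that $J(p)$ is unchanged when a single occurrence of $U$ in $p$ is replaced by $U'$.

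In $p^{-1}$ the altered block consists of inverse letters, both before and after the change, so $I(p^{-1})$ is unchanged. Consider the term of $I(p)$ belonging to a letter $c$ outside the block. It can only be affected if this $c$ lies to the left of the block, with only letters of $A$ in between. Suppose that this is so.
\begin{itemize}
\item For a restart, overflow or auxiliary rule, neither $U$ nor $U'$ begins with a letter of $A\cup\{\#\}$. So the term is unchanged.
\item For an interior rule the term is a value of $H_0$ or of $H_1$, and for an increment rule it is a value of $H_1$. In either case it is unchanged, by Lemma \ref{lem:invariant}(\ref{item:conserved}).
\end{itemize}
The block itself contains a letter $c$ only for restart and overflow rules. By Lemma \ref{lem:invariant}(\ref{item:conserved}), the corresponding term is unchanged by a restart rule and is lowered by one by an overflow rule. Finally, $|p|_y+2|p|_z$ is raised by one by an overflow rule, and is unchanged by every other rule. Hence $J(p)$ is unchanged.
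\end{proof}

\section{Translation lengths of positive words}
\label{sec:Lengths}

For the rest of the proof of Theorem \ref{thm:construction} we fix an arbitrary geometric action of $G_K$ on a CAT(0) space $(X,\rho)$. Recall that $\tau$ is invariant under conjugation, that $\tau(g^n)=|n|\tau(g)$, and that every element $g$ of infinite order translates some geodesic line, an \emph{axis}, by $\tau(g)>0$ \cite[II.6]{BH}. The main result of this section is Lemma \ref{lem:locality}. It says that changes made at two distant places in a word affect its translation length almost independently.

\p{A convex subspace for \boldmath{$V$}}
The stable letters (H1) are present only for the following lemma. Its proof is the usual argument for centralisers (compare \cite{Ruane}).

\begin{lemma}
\label{lem:convex}
The subgroup $V$ acts geometrically on a non-empty closed convex subset $\Omega\subseteq X$.
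\end{lemma}

\begin{proof}
Let $t_1$ and $t_2$ be the stable letters (H1). Their axes in the Bass--Serre tree both pass through the vertex with stabiliser $V$, and they have no edge in common, so they meet only in this vertex. Hence the centraliser of $\{t_1,t_2\}$ is $V$.

For large $R$ the set $\Omega:=\{x\in X:\rho(x,t_1x)\leq R,\ \rho(x,t_2x)\leq R\}$ is non-empty. It is closed, convex and $V$-invariant. Let $X_0$ be a compact set whose translates cover $X$. If $gX_0$ meets $\Omega$ then $g^{-1}t_1g$ and $g^{-1}t_2g$ move a point of $X_0$ by at most $R$, so by properness there are only finitely many possibilities for this pair. Elements $g$ which give the same pair lie in a single coset $Vg$. So $\Omega$ is covered by the $V$-translates of a compact set.
\end{proof}

\p{Locality}
A word is \emph{positive} if it contains no inverse letters.

\begin{lemma}
\label{lem:locality}
There is a constant $C$ such that the following hold for all positive words $P,P',Q,Q',R,R'\in V$.
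\begin{enumerate}
\item\label{item:additive} $|\tau(PQ)-\tau(P)-\tau(Q)|\leq C$.
\item\label{item:local} If $Q$ and $Q'$ have length at least $r\geq1$, then
\[
\big|\tau(PQRQ')-\tau(P'QRQ')-\tau(PQR'Q')+\tau(P'QR'Q')\big|\leq C/r.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega$ be as in Lemma \ref{lem:convex} and fix $o\in\Omega$. The orbit map $V\to\Omega$ is a quasi-isometry, so $\Omega$ is Gromov hyperbolic. A non-empty positive word $g$ translates a line through $1$ in the Cayley tree of $V$, and it has an axis in $\Omega$. By the Morse lemma, the image of the line stays uniformly close to the axis, and its nearest-point projection to the axis backtracks by a uniformly bounded amount. Replace this projection by its running maximum. We obtain a monotone, $g$-equivariant map $\pi$ from the vertices of the line to the axis, with $\rho(vo,\pi(v))\leq D$ for a constant $D$ which is independent of $g$. In particular,
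\begin{equation}
\label{eq:orbit}
|\tau(g)-\rho(o,go)|\leq2D.
\end{equation}
For $g=PQ$ we have $\tau(g)=\rho(\pi(1),\pi(P))+\rho(\pi(P),\pi(g))$, which is within $4D$ of $\rho(o,Po)+\rho(o,Qo)$. Together with \eqref{eq:orbit}, this proves (\ref{item:additive}).

For (\ref{item:local}) take $g=QRQ'P$, and define points $p_0,p_1,q_0,q_1$ by
\[
p_0=\pi(1),\quad p_1=\pi(Q),\quad QRq_0=\pi(QR),\quad QRq_1=\pi(QRQ').
\]
They lie within distance $D$ of $o$, $Qo$, $o$ and $Q'o$ respectively. Define $p_0',p_1',q_0',q_1'$ in the same way from the word $QR'Q'P'$. By monotonicity,
\begin{align*}
\tau(QRQ'P)&=\rho(p_0,p_1)+\rho(p_1,QRq_0)+\rho(q_0,q_1)+\rho(q_1,Q'Pp_0),\\
\tau(QR'Q'P')&=\rho(p_0',p_1')+\rho(p_1',QR'q_0')+\rho(q_0',q_1')+\rho(q_1',Q'P'p_0').
\end{align*}
Estimating the displacements of $p_0'$ and $p_0$ by the triangle inequality gives
\begin{align*}
\tau(QRQ'P')&\leq\rho(p_0',p_1)+\rho(p_1,QRq_0)+\rho(q_0,q_1')+\rho(q_1',Q'P'p_0'),\\
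\tau(QR'Q'P)&\leq\rho(p_0,p_1')+\rho(p_1',QR'q_0')+\rho(q_0',q_1)+\rho(q_1,Q'Pp_0).
\end{align*}
So the sum of the last two translation lengths exceeds the sum of the first two by at most $\Delta_p+\Delta_q$, where
\[
\Delta_p:=\rho(p_0,p_1')+\rho(p_0',p_1)-m,\qquad m:=\rho(p_0,p_1)+\rho(p_0',p_1'),
\]
and $\Delta_q$ is defined likewise.

The triangle inequality gives $\Delta_p\leq4D$. By the CAT(0) four-point condition \cite[II.1.11]{BH}, there is a Euclidean quadrilateral which has the same side lengths as $p_0p_1p_1'p_0'$ and whose diagonals are at least as long. Hence
\[
\rho(p_0,p_1')^2+\rho(p_0',p_1)^2\leq\rho(p_0,p_0')^2+\rho(p_1,p_1')^2+2\rho(p_0,p_1)\rho(p_0',p_1').
\]
The right-hand side is at most $8D^2+m^2/2$. Therefore $(\Delta_p+m)^2\leq16D^2+m^2$, and so $m\Delta_p\leq8D^2$. Now $m\geq2\rho(o,Qo)-4D$, and this grows linearly with the length of $Q$. Combining the two bounds gives $\Delta_p\leq C/(2r)$ for a suitable constant $C$, and the same holds for $\Delta_q$. This proves one of the two inequalities in (\ref{item:local}). The other follows by exchanging $P$ and $P'$.
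\end{proof}

\section{Recovering a point of $K$ from a geometric action}
\label{sec:Extraction}

In this section we show that $\tau$ determines a non-constant continuous function which varies only on $K$ (Proposition \ref{prop:function}). We then prove the remaining results of the introduction.

\p{Simulating the rules}
We first use the maps (H2) and (H3) to mark an arbitrary block of a word.

\begin{lemma}
\label{lem:simulation}
Suppose that the length of $W\in B^{\ast}$ is a power of two, and that $W'$ is obtained from $W$ by applying a rule. Then $\tau(W)=\tau(W')$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the additive group of those sequences $v=(v_0,v_1,\ldots)$ in $\FF_2^2$ which are periodic with period a power of two. We write $v=(s,s')$, where $s$ and $s'$ are sequences in $\FF_2$. Let $N$ be a power of two which is a period of $v$ and is at least $|W|$. Let $W_{v,N}$ be the word $W^{N/|W|}$ with the subscripts $v_0,\ldots,v_{N-1}$ attached to its letters. As $W_{v,2N}=(W_{v,N})^2$, the number $T(v):=\tau(W_{v,N})/N$ does not depend on $N$.

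Write $\mathbf{1}$ for the constant sequence, and put $(\mathsf{S}s)_i:=s_0+\cdots+s_{i-1}$. By (H2), the function $T$ is invariant under adding $(\mathbf{1},0)$ and under $(s,s')\mapsto(s',s)$. The word $W_{v,2N}$ lies in $E$, and the map (H3) replaces its subscripts $(s,s')$ by $(s,s'+\mathsf{S}s)$, which has period $2N$. So $T$ is also invariant under $(s,s')\mapsto(s,s'+\mathsf{S}s)$.

Let $\Pi_0:=\{u\in\Pi: T(v+u)=T(v)\text{ for all }v\in\Pi\}$. This is a subgroup which contains $(\mathbf{1},0)$. It is invariant under the last two maps, since they are automorphisms of $\Pi$ which preserve $T$. So if $\Pi_0$ contains $(s,0)$, then it contains $(s,\mathsf{S}s)$, $(0,\mathsf{S}s)$ and $(\mathsf{S}s,0)$. Hence it contains $(\mathsf{S}^j\mathbf{1},0)$ for all $j\geq0$. Now $(\mathsf{S}^j\mathbf{1})_i\equiv\binom{i}{j}\pmod 2$. If $N$ is a power of two then these sequences, for $0\leq j<N$, have period $N$ and are linearly independent. They therefore span the sequences of period $N$. So $\Pi_0$ contains every element $(s,0)$ of $\Pi$.

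It follows that $\tau(W)$ is unchanged when any set of letters of $W$ is given the subscript $(1,0)$. The same holds for $W'$. Write $W=PUQ$ and $W'=PU'Q$, where $U\to U'$ is a rule. The words $PU^{\bullet}Q$ and $PU'^{\bullet}Q$ are conjugate by (H4), and the result follows.
\end{proof}

\p{The function \boldmath{$f$}}
We write $\xi|n$ for the first $n$ digits of $\xi$. We say that $f\colon\{0,1\}^{\NN}\to\RR$ is \emph{computable from $\tau$} if there is a constant $C'$ such that, using any oracle for $\tau$, we can compute from $\xi|n$ a rational number within $C'/n$ of $f(\xi)$. Such a function is continuous.

\begin{proposition}
\label{prop:function}
Suppose that no element of $K$ ends in $111\cdots$. Then there is a non-constant function $f\colon\{0,1\}^{\NN}\to\RR$, computable from $\tau$, such that:
\begin{enumerate}
\item\label{item:locconst} $f$ is constant in a neighbourhood of each $\xi\not\in K$; and
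\item\label{item:descends} $f(\xi)=f(\xi')$ whenever $\val(\xi)=\val(\xi')$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $C$ be as in Lemma \ref{lem:locality}, and let $N$ be a large integer, to be chosen below. For each $n\geq1$ let $m(n)$ be the least integer $m\geq n$ such that $N+1+n+m$ is a power of two. For $0\leq i\leq N$ put $L_i:=z^iy^{N-i}$, and for a word $u$ of $n$ digits put
\[
F_i(u):=\tau\big(L_i\,c\,\widehat u\,\#^{m(n)}\big)-\tau\big(L_i\,{\ast}\,\widehat u\,\#^{m(n)}\big).
\]
By Lemma \ref{lem:locality}(\ref{item:additive}) we have $|F_i(u)|\leq C_0:=|\tau(c)-\tau(\ast)|+4C$. Note that $C_0$ does not depend on $N$.

Suppose that $u$ and $u'$, possibly of different lengths, share their first $r$ digits. Apply Lemma \ref{lem:locality}(\ref{item:local}) with $P=L_ic$, $P'=L_i{\ast}$ and $Q'=\#^r$, and with $Q$ the first $r$ letters of $\widehat u$. This gives $|F_i(u)-F_i(u')|\leq C/r$. Hence the limit
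\[
f_i(\xi):=\lim_{n\to\infty}F_i(\xi|n)
\]
exists, and $f_i$ is computable from $\tau$.

Lemma \ref{lem:simulation} applies to both words in the definition of $F_i(u)$. By the rules ${\ast}a\to{\ast}{\ast}$, the second of them has translation length
\[
T_{i,n}:=\tau\big(L_i\,{\ast}^{n+1}\,\#^{m(n)}\big),
\]
which does not depend on the digits of $u$. Therefore, by (S3), we have $F_i(u)=F_i(u^+)$ whenever $u\neq(b-1)\cdots(b-1)$ is accepted.

We now show that each $f_i$ satisfies (\ref{item:locconst}) and (\ref{item:descends}). Let $\xi\not\in K$, and let $u_0$ be a prefix of $\xi$ as in (T2). The extensions of $u_0$ of any given length are all accepted, and they are consecutive under $u\mapsto u^+$, so $F_i$ is constant on them. Hence $f_i$ is constant on the sequences beginning with $u_0$, which proves (\ref{item:locconst}). If $\xi\neq\xi'$ have the same value then one of them, say $\xi$, ends in $111\cdots$. So $\xi\not\in K$. For all large $n$ the word $\xi|n$ is then accepted, and $(\xi|n)^+=\xi'|n$. This proves (\ref{item:descends}).

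It remains to show that some $f_i$ is non-constant. Let $\xi_0=000\cdots$ and $\xi_1=111\cdots$. As $\xi_1\not\in K$, the word $\xi_1|n$ is accepted for all large $n$. For $i<N$ the word $L_i$ ends in $y$. So (S3) and the rule $yz\to zy$ transform $L_i\,c\,\widehat{\xi_1|n}\,\#^{m(n)}$ into $L_{i+1}\,c\,\widehat{\xi_0|n}\,\#^{m(n)}$. By Lemma \ref{lem:simulation},
\[
F_i(\xi_1|n)-F_{i+1}(\xi_0|n)=T_{i+1,n}-T_{i,n}.
\]
By Lemma \ref{lem:locality}(\ref{item:additive}) and (H5),
\[
T_{N,n}-T_{0,n}\geq\tau(z^N)-\tau(y^N)-2C=N\tau(y)-2C.
\]
Summing over $i$ and letting $n\to\infty$, we obtain
\[
\sum_{i=0}^{N-1}\big(f_i(\xi_1)-f_{i+1}(\xi_0)\big)\geq N\tau(y)-2C.
\]
If every $f_i$ were constant then the left-hand side would equal $f_0-f_N\leq2C_0$. As $\tau(y)>0$, this is impossible once $N>(2C_0+2C)/\tau(y)$.
\end{proof}

\p{Proofs of the main results}
We begin by completing the proof of Theorem \ref{thm:construction}.

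\begin{proof}[Proof of Theorem \ref{thm:construction}(\ref{point:extraction})]
Let $f$ be given by Proposition \ref{prop:function}. The map $\val\colon\{0,1\}^{\NN}\to[0,1]$ is a quotient map, so $f$ induces a non-constant continuous function on $[0,1]$. Hence $f$ takes uncountably many values. It takes only countably many values outside $K$, and so $K$ is uncountable.

Call a finite binary word $u$ \emph{active} if $f(u000\cdots)\neq f(u111\cdots)$. If $u$ is active then an oracle for $\tau$ allows us to confirm this in finite time. As $f(u0111\cdots)=f(u1000\cdots)$ for all $u$, if no word were active then $f$ would be constant on the dense set of eventually constant sequences. So some word $u_0$ is active. The same identity shows that if $u$ is active then at least one of $u0$ and $u1$ is active, and we can find one which is by testing both in parallel. Starting from $u_0$, we thus compute a sequence $\xi$ all of whose long prefixes are active. Then $f$ is not constant in any neighbourhood of $\xi$, so $\xi\in K$.
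\end{proof}

Theorem \ref{thm:noncomputable} follows by taking $K$ to consist of random sequences.

\begin{proof}[Proof of Theorem \ref{thm:noncomputable}]
Let $K$ be the complement of the first set in a universal Martin-L\"of test \cite{MartinLof}. Then $K$ is effectively closed, $\lambda(K)\geq1/2$, and every element of $K$ is Martin-L\"of random. Random sequences are not computable, and in particular none of them ends in $111\cdots$. Now apply both parts of Theorem \ref{thm:construction} to $G:=G_K$.
\end{proof}

Note that we only ever evaluated $\tau$ on positive words $g\in V$. By \eqref{eq:orbit}, for any $o\in X$ the difference between $\tau(g)$ and $\rho(o,g^no)/n$ is $O(1/n)$, uniformly over such $g$. So every orbit metric of $G$ also computes a random sequence.

For Theorem \ref{thm:sigma2} we use sets which are either cylinders or single points.

\begin{proof}[Proof of Theorem \ref{thm:sigma2}]
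Let $K_e$ be the set of sequences which agree with $0101\cdots$ in their first $m$ bits for every integer $m\leq|W_e|$. It is effectively closed, and a machine defining it can be computed from $e$. Let $\mathcal{P}_e$ be the presentation of $G_{K_e}$. If $W_e$ is finite then $\lambda(K_e)=2^{-|W_e|}$, so $G_{K_e}$ is CAT(0) by Theorem \ref{thm:construction}(\ref{point:existence}). If $W_e$ is infinite then $K_e=\{0101\cdots\}$, so $G_{K_e}$ is not CAT(0) by Theorem \ref{thm:construction}(\ref{point:extraction}). Finally, the set $\operatorname{Fin}:=\{e: W_e\text{ is finite}\}$ is $\Sigma^0_2$-complete \cite[Chapter IV]{Soare}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corol:recognition}]
The word problem is uniformly solvable in the presentations $\mathcal{P}_e$. So if any of the three assertions failed then, by Theorem \ref{thm:sigma2}, the set $\operatorname{Fin}$ would be decidable with an oracle for the halting problem. This is impossible for a $\Sigma^0_2$-complete set.
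\end{proof}

\section{Questions}
\label{sec:Qns}

Our results suggest the following problems.

\p{The exact complexity}
Theorem \ref{thm:sigma2} gives only a lower bound. The definition of a CAT(0) group quantifies over metric spaces, and so it gives no arithmetical upper bound.
\begin{question}
Is the set of finite presentations of CAT(0) groups arithmetical?
\end{question}

\p{Tamer spaces}
The spaces in Proposition \ref{prop:gluing} are assembled from convex subsets of an infinite-dimensional space. We have no control over their dimension, and their geodesics need not extend.
\begin{question}
Does Theorem \ref{thm:sigma2} remain true if CAT(0) spaces are required to be finite-dimensional, or to be geodesically complete?
\end{question}

\p{Other groups}
The groups $G_K$ contain direct products of non-abelian free groups, and so they are far from being hyperbolic. A hyperbolic group which is not CAT(0) has recently been announced \cite{OpenAI}.
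\begin{question}
Is it decidable whether a given hyperbolic group is CAT(0)? What about a one-relator group, or a free-by-cyclic group?
\end{question}

\end{document}
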